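# Characteristic polynomials of symmetric integer matrices have positive density

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge 3$. We prove that a positive proportion of the totally real monic integer polynomials of degree $n$ are characteristic polynomials of symmetric $n\times n$ integer matrices. For $n=2$ the proportion is zero. We deduce this from a stronger result: for every $\varepsilon>0$, one fixed denominator suffices to realize by rational symmetric matrices all polynomials without local obstruction, apart from a set of upper density $\varepsilon$. We also prove that, for odd $n$, almost every totally real polynomial of degree $n$ is the minimal polynomial of a symmetric integer matrix of size $2n$.

*Keywords:* Symmetric matrices, Characteristic polynomial, Minimal polynomial, Transfer, Class groups, Geometry of numbers

*2020 MSC Codes:* 11C20, 15B36, 11E12, 11R29, 11R45

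**Notation.**

- The degree $n\ge3$ is fixed, and $d=n(n+1)/2$. Implied constants may depend on $n$.
- $\mathcal P(H)$ is the set of monic $f\in\mathbb Z[X]$ of degree $n$ with all roots in the real interval $[-H,H]$. Their coefficient vectors are the integer points in the dilate, by $a_i\mapsto H^ia_i$, of a compact semialgebraic set with nonempty interior. Hence $|\mathcal P(H)|\sim\omega H^d$ for some $\omega>0$, and $\mathcal P(H)$ equidistributes modulo any fixed integer. Densities are taken in $\mathcal P(H)$ as $H\to\infty$.
- If $R$ is a commutative ring and $f\in R[X]$ is monic of degree $n$, then $\alpha$ is the class of $X$ in $R[X]/(f)$, and $\tau(x)$ is the coefficient of $\alpha^{n-1}$ in $x$. If $f\in\mathbb Z[X]$ is irreducible, we put $K=\mathbb Q(\alpha)$ and $\nu=[\mathcal O_K:\mathbb Z[\alpha]]$.
- $I_n$ denotes the unit form of rank $n$, symmetric or Hermitian according to context.

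## 1. Introduction

The study of minimal and characteristic polynomials of symmetric matrices began over fields. Krakowski [Kr] determined the minimal polynomials in characteristic different from two, and Berhuy [Ber] settled characteristic two. Bender [Ben] showed that every totally real polynomial of odd degree over $\mathbb Q$ is the characteristic polynomial of a rational symmetric matrix.

Over $\mathbb Z$ the question goes back to Faddeev [Fa], and it is much harder. Estes and Guralnick [EG] proved that a separable totally real monic polynomial of degree at most four is the minimal polynomial of a symmetric integer matrix, and conjectured the same in every degree. Dobrowolski [Do] disproved the conjecture, and McKee and Yatsyna [MY] gave counterexamples in every degree at least six. In the positive direction, Elgamal [El] recently proved that $f^4$ is a characteristic polynomial when $f$ defines a primitive totally real field and has large discriminant in terms of its degree. He conjectures that $f^2$ is one for every totally real irreducible quintic.

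For $f$ itself there is no room to spare. The number of symmetric integer matrices with eigenvalues in $[-H,H]$ has order $H^d$, and so does $|\mathcal P(H)|$. A polynomial therefore has boundedly many realizations on average, and these might all belong to a set of polynomials of density zero. This does happen in degree two, where the discriminant must be a sum of two squares. The usual way to exclude it is to bound a second moment, here that of the $2$-torsion in class groups of monogenic orders. To our knowledge, such a bound is available only for cubic fields [BSS].

We show that degree two is the only exception.

**Theorem 1.1.** *For every $n\ge3$, the characteristic polynomials of symmetric matrices of $\mathrm M_n(\mathbb Z)$ have positive lower density.*

**Corollary 1.2.** *The symmetric matrices of $\mathrm M_n(\mathbb Z)$ with entries in $[-H,H]$ have $\asymp H^{n(n+1)/2}$ distinct spectra. For some constant $C=C(n)$, a positive proportion of them share their spectrum with at most $C$ others.*

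Call $f$ *admissible* if it is the characteristic polynomial of a symmetric matrix over $\mathbb Q_p$ for every prime $p$. By Bender's theorem, all totally real polynomials of odd degree are admissible. Theorem 1.1 comes from the following local-global principle with bounded denominators.

**Theorem 1.3.** *Let $n\ge3$ and $\varepsilon>0$. There is an integer $m\ge1$ such that every admissible totally real $f$, outside a set of upper density at most $\varepsilon$, is the characteristic polynomial of a symmetric matrix of $\frac1m\mathrm M_n(\mathbb Z)$.*

Our last result replaces the denominator by a doubling of the size.

**Theorem 1.4.** *Let $n\ge3$. Outside a set of density zero, a totally real $f$ is the characteristic polynomial of a Hermitian matrix over $\mathbb Z[i]$ if and only if it is so over $\mathbb Z_2[i]$. The local condition holds whenever $f$ is not a square modulo $2$.*

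*In particular, if $n$ is odd, then for almost every $f$ the least size of a symmetric integer matrix with minimal polynomial $f$ is $n$ or $2n$.*

For $n=5$, this proves Elgamal's conjecture for a set of quintics of density one.

As in [Ben] and [Ber], we look for a transfer that is isomorphic to the unit form. Class field theory gives one after the introduction of an auxiliary prime, and the main point is that this prime is *bounded* for most $f$. To prove this we count the characters that could obstruct a small prime, rather than the matrices themselves, so that a first moment is enough. The count is a variant of those of Bhargava and Gross [BG], Shankar and Wang [SW] and Siad [Si]; we give a direct proof covering all signatures. Theorem 1.4 combines the large sieve with Linnik's idea of moving between lattices by prime ideals (see [EMV]).

## 2. Transfers and local conditions

Let $f\in R[X]$ be monic of degree $n$. For $\lambda\in R[X]/(f)$, consider the transfer
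$$b_\lambda(x,y)=\tau(\lambda xy).$$
Multiplication by $\alpha$ is self-adjoint for $b_\lambda$. In the basis $(1,\alpha,\dots,\alpha^{n-1})$, the Gram matrix of $b_1$ is anti-triangular with ones on the antidiagonal. Thus $b_1$ is perfect, and
$$\det b_\lambda=(-1)^{n(n-1)/2}N(\lambda).\tag{2.1}$$
We will also use Euler's formula $\mathrm{Tr}(y)=\tau(f'(\alpha)y)$. The first lemma is classical.

**Lemma 2.2.** *Let $k$ be a field, let $f\in k[X]$ be separable, and put $E=k[X]/(f)$. Let $T$ be a self-adjoint operator with characteristic polynomial $f$ on a non-degenerate symmetric bilinear space $(V,b)$. Then $(V,b,T)\simeq(E,b_\lambda,\alpha)$ for a unique $\lambda\in E^\times/E^{\times2}$. The automorphisms of this triple are the square roots of $1$ in $E$.*

*In particular, $f$ is the characteristic polynomial of a symmetric matrix over $k$ if and only if some $b_\lambda$ is isomorphic to $I_n$.*

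*Proof.* The $E$-module $V$ is free of rank one, so we may identify it with $E$. Then $b(x,y)=b(xy,1)$. Since $b_1$ is perfect, $b=b_\lambda$ for some $\lambda$, which is a unit by (2.1). Replacing the generator by $x$ replaces $\lambda$ by $\lambda x^2$. All the assertions follow. ∎

We call $\lambda$ the *invariant* of the triple. In the same way, let $k$ be $\mathbb Q$ or $\mathbb Q_2$. A self-adjoint operator with characteristic polynomial $f$ on a Hermitian $k(i)$-space is then isomorphic to $\alpha$ acting on $E[i]$ with a form
$$h_\lambda(x,y)=\tau(\lambda x\bar y),\qquad\lambda\in E^\times.$$
Its determinant is again given by (2.1).

**Lemma 2.3.** *Let $f\in\mathbb Z_p[X]$ be monic of degree $n$, and assume that $f$ is not a square modulo $p$.*

1. *If $p$ is odd, $f$ is the characteristic polynomial of a symmetric matrix over $\mathbb Z_p$.*
2. *If $p=2$, $f$ is the characteristic polynomial of a Hermitian matrix over $\mathbb Z_2[i]$.*

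*Proof.* Put $R=\mathbb Z_p[X]/(f)$.

(1) The reduction of $f$ has an irreducible factor $g$ of odd multiplicity $e$. On the corresponding local factor of $R/pR$, the norm is the $e$-th power of the norm from $\mathbb F_p[X]/(g)$. It therefore takes a non-square value. So $\det b_\lambda$ is a square for some $\lambda\in R^\times$, and then $b_\lambda\simeq I_n$ over $\mathbb Z_p$.

(2) Here $f'\not\equiv0\pmod 2$. If $A,B$ are symmetric matrices over $\mathbb F_2$ and $A$ has zero diagonal, then
$$\tfrac{d}{dX}\det(XA-B)=\mathrm{tr}\big(A\,\mathrm{adj}(XA-B)\big)=0.$$
Hence, for $\lambda\in R^\times$, the form $b_\lambda$ is not alternating modulo $2$. It is thus diagonalizable over $\mathbb Z_2$.

The norms of units of $\mathbb Z_2[i]$ form the group $1+4\mathbb Z_2$, so $h_\lambda\simeq\langle\pm1,\dots,\pm1\rangle$. The Hermitian form $\langle-1,-1\rangle$ represents $-3\in1+4\mathbb Z_2$, so it is isomorphic to $\langle1,1\rangle$. Consequently $h_\lambda\simeq I_n$ as soon as $\det h_\lambda\equiv1\pmod4$.

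By Euler's formula, some $y\in R$ has odd trace. Then $N(1+2y)\equiv-1\pmod4$, and either $\lambda=1$ or $\lambda=1+2y$ works. ∎

**Lemma 2.4.** *The polynomials $f$ such that $p^2\mid\mathrm{disc}(f)$ for some prime $p>P$ have upper density $O(1/P)$.*

*Moreover, given $\varepsilon>0$, there are $P\ge2$, $N\ge1$ and $\eta>0$ with the following property. For large $H$, all but $\varepsilon|\mathcal P(H)|$ elements of $\mathcal P(H)$ are irreducible and satisfy*
$$p^2\nmid\mathrm{disc}(f)\ \text{ for all }p>P,\qquad\nu\le N,\qquad\mathrm{disc}(f)\ge\eta H^{n(n-1)}.\tag{2.5}$$

*Proof.* The condition $p^2\mid\mathrm{disc}(f)$ holds for a proportion $O(p^{-2})$ of the classes modulo $p^2$. So the primes $P<p\le H^{1/2}$ account for $O(H^d/P)$ polynomials. By Bhargava, Shankar and Wang [BSW, Theorem 1.5], the number of monic polynomials with $|a_i|\ll H^i$ whose discriminant is divisible by the square of a prime $p>H^{1/2}$ is $O_\delta(H^{d-1/5+\delta})$. This proves the first assertion.

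Reducible polynomials have density zero. For fixed $p$, the density of those with $p^e\mid\mathrm{disc}(f)$ tends to $0$ as $e\to\infty$. Since $\nu^2\mid\mathrm{disc}(f)$, this allows us to bound $\nu$. The last condition in (2.5) removes a region whose relative volume tends to $0$ with $\eta$. ∎

**Lemma 2.6.** *Admissible polynomials have positive lower density.*

*Proof.* Choose $e$ so that every $f\equiv X(X-1)\cdots(X-n+1)\pmod{2^e}$ splits over $\mathbb Q_2$. Such an $f$ is the characteristic polynomial of a diagonal matrix over $\mathbb Q_2$.

A polynomial can be a square modulo $p$ only if $n$ is even. This happens with density $p^{-n/2}\le p^{-2}$, and it forces $p^2\mid\mathrm{disc}(f)$. By Lemmas 2.3 and 2.4, the lower density of admissible polynomials is at least
$$2^{-en}\prod_{2<p\le P}(1-p^{-2})-O(1/P),$$
which is positive for large $P$. ∎

## 3. Counting self-adjoint operators on lattices

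In this section, a *triple* $(L,b,T)$ consists of a free $\mathbb Z$-module $L$ of rank $n$, a non-degenerate symmetric bilinear form $b:L\times L\to\mathbb Z$ of any signature, and a self-adjoint endomorphism $T$ whose characteristic polynomial $f$ is irreducible and totally real.

By Lemma 2.2, we may view $L$ as a lattice in $K$, with $b=b_\lambda$ and $T=\alpha$. The only automorphisms of a triple are $\pm1$. Following [BG] and [SW], we call it *distinguished* if $\lambda\in\mathbb Q^\times K^{\times2}$.

Triples may be produced as follows. Write $\lambda\mathcal O_K=\mathfrak c\,\mathfrak a^{-2}$ with $\mathfrak c$ an integral ideal. Since $\nu\mathcal O_K\subset\mathbb Z[\alpha]$, formula (2.1) shows that
$$(\nu\mathfrak a,b_\lambda,\alpha)\ \text{ is a triple, with }\ |\det b|=\nu^{2n-2}N\mathfrak c.\tag{3.1}$$

A triple carries a Euclidean norm, defined by
$$|x|^2=\sum_{\sigma:K\to\mathbb R}\big|\sigma(\lambda/f'(\alpha))\big|\,\sigma(x)^2.$$
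For this norm $L$ has covolume $|\det b|^{1/2}$. If $f\in\mathcal P(H)$, then
$$|b(x,y)|\le|x||y|,\qquad|Tx|\le H|x|.$$
Let $\mu_1\le\dots\le\mu_n$ be the successive minima of $L$. Recall that $L$ has a basis with $|e_i|\le n\mu_i$.

**Lemma 3.2.** *Let $W\subset K$ be a $\mathbb Q$-subspace of dimension $g$, where $1\le g<n$. If $\dim(W+\alpha W)\le g+1$, then $W$ has a basis of the form $x,\alpha x,\dots,\alpha^{g-1}x$.*

*Proof.* The case $g=1$ is clear. Let $g>1$. Since $W$ is not stable under $\alpha$, the space $W_1=W\cap\alpha^{-1}W$ has dimension $g-1$. Also $W_1+\alpha W_1\subset W$. By induction $W_1$ has a basis $x,\dots,\alpha^{g-2}x$, and then $W$ contains $x,\dots,\alpha^{g-1}x$. ∎

**Proposition 3.3.** *Let $\Delta,Y\ge1$ and $H\ge2$. Up to isomorphism, the number of non-distinguished triples with $|\det b|\le\Delta$, $f\in\mathcal P(H)$ and $\mu_n>Y$ is*
$$O_\Delta\big(H^d(Y^{-1/2}+H^{-1/3})\big).$$

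*Proof.* Implied constants may depend on $\Delta$. Fix a basis with $|e_i|\le n\mu_i$.

**Step 1: the shape of the lattice.** Since $b$ is non-degenerate, $b(e_k,e_l)$ is a nonzero integer for some $k\le i$ and $l\le n+1-i$. Hence $\mu_i\mu_{n+1-i}\gg1$. Minkowski's second theorem gives $\prod\mu_i\asymp1$, so $\mu_i\mu_{n+1-i}\asymp1$. We may therefore choose powers of two $t_1\le\dots\le t_n$ such that
$$t_i\asymp\mu_i,\qquad t_it_{n+1-i}=1.$$
Put $s_k=t_{k+1}/t_k$, so that $s_k=s_{n-k}$. No proper nonzero subspace of $K$ is stable under $T$. Hence $\mu_{k+1}\le H\mu_k$, and
$$s_k\ll H\qquad(1\le k<n).\tag{3.4}$$

Let $g=\lfloor(n-1)/2\rfloor$ and $g'=n-1-g\in\{g,g+1\}$. Note that $t_gt_{g'}=1/(s_gs_{g+1})$. We claim that
$$s_gs_{g+1}\ll H.\tag{3.5}$$

Suppose instead that $Ht_gt_{g'}$ is below a sufficiently small constant. By (3.4), $t_{g'}^2$ is small too. Let $W$ and $W'$ be the $\mathbb Q$-spans of the first $g$ and the first $g'$ basis vectors. Integrality gives
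$$b(W',W')=0,\qquad b(TW,W')=0.$$
Thus $W+TW$ lies in $W'^\perp$, which has dimension $g+1$. By Lemma 3.2, $W$ has a basis $x,\dots,T^{g-1}x$, and $W'^\perp$ is spanned by $x,\dots,T^gx$.

If $n$ is odd, then $W'=W$, and $b(T^kx,x)=0$ for $k\le2g-1=n-2$. If $n$ is even, then $W'^\perp=W'$ is totally isotropic, and $b(T^kx,x)=0$ for $k\le2g=n-2$. In both cases $\tau(\lambda x^2\alpha^k)=0$ for $0\le k\le n-2$, which means that $\lambda x^2\in\mathbb Q$. The triple is then distinguished, a contradiction. This proves (3.5).

**Step 2: triples of a given shape.** Fix $t=(t_1,\dots,t_n)$ and put $x_{ij}=1/(t_it_j)$. Then $x_{ij}\ge1$ if $i+j\le n+1$, and $x_{ij}\le1$ if $i+j\ge n+1$.

Consider the bases
$$e_j'=e_j+\sum_{i<j}c_{ij}e_i,\qquad c_{ij}\in\mathbb Z,\quad 0\le c_{ij}\le t_j/t_i.$$
They satisfy $|e_j'|\ll t_j$, and their number is at least
$$\prod_{i<j}\frac{t_j}{t_i}=\prod_{\substack{i\le j\\ i+j\le n}}x_{ij}\prod_{\substack{i<j\\ i+j\le n}}x_{ij}.$$
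Each of them gives a pair of symmetric integer matrices
$$A=(b(e'_i,e'_j)),\qquad B=(b(Te_i',e_j')).$$
This pair determines the triple, and it determines the basis up to sign.

We have $|A_{ij}|\ll t_it_j$. So the number of possible $A$ is
$$\ll\prod_{i\le j}\max(1,t_it_j)=\prod_{\substack{i\le j\\ i+j\le n}}x_{ij}.$$
We have $|B_{ij}|\ll Ht_it_j$ and $\prod_{i\le j}t_it_j=1$. So the number of possible $B$ is
$$\ll\prod_{i\le j}\max(1,Ht_it_j)=H^d\prod_{\substack{i\le j\\ i+j\le n}}\max(1,x_{ij}/H).$$
Dividing by the number of bases, we find $O(H^dF(t))$ triples of shape $t$, where
$$F(t)=\prod_{\substack{i\le j\\ i+j\le n}}\max(1,x_{ij}/H)\prod_{\substack{i<j\\ i+j\le n}}x_{ij}^{-1}.$$

**Step 3: summation over the shapes.** We have $x_{ij}=s_jx_{i,j+1}$. In the first product, the factors with $i+j=n$ are $O(1)$ by (3.4). Pair each remaining factor $(i,j)$ with the factor $(i,j+1)$ of the second product. This gives
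$$F(t)\ll\prod_{\substack{i\le j\\ i+j\le n-1}}\max(t_it_{j+1},\,s_j/H),$$
and every factor on the right is $O(1)$.

If $n$ is odd, then $s_g=s_{g+1}\ll H^{1/2}$ by (3.5). In that case, and also if $n$ is even and $s_g\le H^{1/2}$, the factor $(1,g)$ is $O(t_1+H^{-1/2})$, because $t_{g+1}\le1$.

If $n$ is even and $s_g>H^{1/2}$, then $s_{g+1}\ll H^{1/2}$ and $t_1t_{g+2}=t_1/t_{g+1}\le1/s_g$. The factor $(1,g+1)$ is then $O(H^{-1/2})$.

Hence $F(t)\ll t_1+H^{-1/2}$ in all cases. There are at most $(k+1)^n$ shapes with $t_1=2^{-k}$. Moreover $2^k\gg Y$, and $k\ll\log H$ by (3.4). Summing over $k$ gives the result. ∎

We next attach signs to a pair of matrices over a finite field. Let $q$ be an odd prime, and let $A,B$ be symmetric $n\times n$ matrices over $\mathbb F_q$, with $A$ invertible. The operator $A^{-1}B$ is self-adjoint for $A$.

Suppose that its characteristic polynomial $\bar f$ is separable. Its invariant then has a component $\lambda_g$ in the field $\mathbb F_q[X]/(g)$ for each irreducible factor $g$ of $\bar f$. We set
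$$w_q(A,B)=\sum_{\deg g=2}\chi(\lambda_g),$$
where $\chi$ is the quadratic character of that field. If $\bar f$ is not separable, we set $w_q(A,B)=0$.

**Lemma 3.6.** *For every invertible symmetric $A$, we have $\sum_Bw_q(A,B)=0$.*

*Proof.* Fix a separable $\bar f$ with $r$ irreducible factors, one of which is a quadratic $g$. Forms over $\mathbb F_q$ are classified by rank and determinant. By Lemma 2.2, an invariant $\lambda$ therefore occurs if and only if $\det b_\lambda\equiv\det A$ modulo squares. It then occurs for exactly $|\mathrm O(A)|/2^r$ matrices $B$.

Since $n\ge3$, there is a second factor $g_1$. Multiplying both $\lambda_g$ and $\lambda_{g_1}$ by non-squares preserves the determinant class and changes the sign of $\chi(\lambda_g)$. So the contributions of $(\bar f,g)$ cancel. ∎

Now let $S$ be a finite set of primes containing $2$, and let $f$ be irreducible. Define the finite group
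$$G=\{u\in K^\times/K^{\times2}\ :\ v_{\mathfrak p}(u)\text{ is even for every }\mathfrak p\text{ not above }S\}.$$
Let $G_0\subset G$ be the subgroup of classes represented by rational numbers. For a prime $\mathfrak q$ not above $S$, put $\psi_{\mathfrak q}(u)=1$ if $u$ is a square in $K_{\mathfrak q}$, and $\psi_{\mathfrak q}(u)=-1$ otherwise. This is a character of $G$.

If $\mathfrak q$ has residue degree two and lies over a prime not dividing $\mathrm{disc}(f)$, then $\psi_{\mathfrak q}$ is trivial on $G_0$. The next result is a Chebotarev theorem with bounded primes, valid for most $f$.

**Proposition 3.7.** *Given $S$, $N\ge1$ and $\varepsilon>0$, there is a finite set $\mathcal Q$ of primes, disjoint from $S$, with the following property. For large $H$, and for all but $\varepsilon|\mathcal P(H)|$ of the irreducible $f\in\mathcal P(H)$ with $\nu\le N$, every character of $G/G_0$ equals $\psi_{\mathfrak q}$ for some prime $\mathfrak q$ of residue degree two above a prime $q\in\mathcal Q$ with $q\nmid\mathrm{disc}(f)$.*

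*Proof.* Put $\Delta=N^{2n}\prod_{p\in S}p^n$. For $u\in G$ we may write $u\mathcal O_K=\mathfrak c\,\mathfrak a^{-2}$, with $\mathfrak c$ squarefree and supported above $S$. By (3.1), each pair $(f,u)$ with $u\notin G_0$ gives a non-distinguished triple with $|\det b|\le\Delta$. Distinct pairs give non-isomorphic triples.

By Proposition 3.3, we can fix $Y$ so that, for large $H$, at most $\frac\varepsilon3|\mathcal P(H)|$ of these triples have $\mu_n>Y$. We discard the corresponding polynomials.

Let $\mathcal Q$ be a set of $k$ large primes, all greater than $\Delta$. For $u\in G$, set
$$Z(f,u)=\sum_{\mathfrak q}\psi_{\mathfrak q}(u),$$
where $\mathfrak q$ runs over the primes of residue degree two above those $q\in\mathcal Q$ which do not divide $\mathrm{disc}(f)$.

The term $Z(f,1)$ counts the irreducible quadratic factors of the separable reductions of $f$ modulo the primes of $\mathcal Q$. As $H\to\infty$, these $k$ reductions become independent and uniform. So the mean of $Z(f,1)$ is at least $2ck$ for some $c=c(n)>0$, and its variance is $O(k)$. By Chebyshev's inequality,
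$$Z(f,1)\ge ck\tag{3.8}$$
outside a set of upper density $O(1/k)$.

Now let $u\notin G_0$. The associated triple has a basis with $|e_i|\le nY$. Let $A,B$ be the Gram matrices of $b$ and $b(T\cdot,\cdot)$ in this basis.

If $q\in\mathcal Q$ does not divide $\mathrm{disc}(f)$, then $L\otimes\mathbb Z_q$ is free over $\mathbb Z_q[\alpha]$, say with generator $x$. Since $q\nmid\det b$, the element $ux^2$ is a unit of $\mathbb Z_q[\alpha]$. Its reduction is the invariant of the triple modulo $q$. Therefore
$$Z(f,u)=\sum_{q\in\mathcal Q}w_q(A,B).$$

The matrix $A$ lies in a finite set depending only on $Y$ and $\Delta$, and $B$ has entries at most $n^2Y^2H$ in absolute value. Fix $A$, and let $B$ run through this box. By the Chinese remainder theorem and Lemma 3.6, the terms $w_q(A,B)$ become independent with mean zero as $H\to\infty$. They are bounded by $n/2$. The Cauchy–Schwarz inequality now gives, for large $H$,
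$$\sum_f\sum_{u\notin G_0}|Z(f,u)|\le C(Y,\Delta)\sqrt k\,H^d,$$
where $f$ runs over the polynomials not discarded.

Since $C(Y,\Delta)$ does not depend on $k$, we can choose $k$ so large that at most $\frac{2\varepsilon}3|\mathcal P(H)|$ further polynomials violate (3.8) or the inequality
$$\sum_{u\notin G_0}|Z(f,u)|<ck.$$

Let $f$ be one of the remaining polynomials, and let $\sigma$ be a character of $G/G_0$. The number of our primes $\mathfrak q$ with $\psi_{\mathfrak q}=\sigma$ is
$$\frac1{|G|}\sum_{u\in G}\sigma(u)Z(f,u)\ \ge\ \frac1{|G|}\Big(Z(f,1)-\sum_{u\notin G_0}|Z(f,u)|\Big)>0.\qquad∎$$

## 4. Hermitian lattices

Let $\mathcal X$ be the finite set of isometry classes in the genus of the Hermitian $\mathbb Z[i]$-lattice $I_n$. For $L$ in this genus, the self-adjoint endomorphisms of $L$ form a $\mathbb Z$-lattice $\mathrm{Herm}(L)$ of rank $n^2$. Call $T\in\mathrm{Herm}(L)$ *exceptional* if its characteristic polynomial is not that of a Hermitian matrix over $\mathbb Z[i]$.

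Let $p=\pi\bar\pi$ be a prime congruent to $1$ modulo $4$, and let $W$ be a hyperplane of $L/\pi L$. The *neighbour* $L_W$ is defined locally: it is the preimage of $W$ at $\pi$, the dual of this preimage at $\bar\pi$, and $L$ at all other primes. It lies in the genus of $L$. If $T\in\mathrm{Herm}(L)$ stabilizes $W$, then it stabilizes $L_W$.

**Lemma 4.1.** *There is $c>0$ such that, for all large $p\equiv1\pmod4$ and all $L$ in the genus, at least a proportion $c$ of the hyperplanes $W$ satisfy $L_W\simeq I_n$.*

*Proof.* Let $U$ be the unitary group of $I_n$, and let $\mathcal K\subset U(\mathbb A_f)$ be the stabilizer of this lattice. Give $\mathcal X=U(\mathbb Q)\backslash U(\mathbb A_f)/\mathcal K$ the probability measure induced by Haar measure. Let $\varphi$ be the indicator function of $[I_n]$ minus its mean.

We have $U(\mathbb Q_p)\simeq\mathrm{GL}_n(\mathbb Q_p)$. Averaging over neighbours is the normalized Hecke operator $T_p$ attached to $g=\mathrm{diag}(p,1,\dots,1)$.

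By strong approximation, a function on $U(\mathbb Q)\backslash U(\mathbb A_f)$ which is invariant under $\mathcal K$ and $\mathrm{SL}_n(\mathbb Q_p)$ factors through the determinant. It is then constant, because $\det\mathcal K$ contains all integral local elements of norm one and $\mathbb Z[i]$ is principal. Hence $\varphi$ is orthogonal to the $\mathrm{SL}_n(\mathbb Q_p)$-invariant vectors.

We use the following case of [Oh, Theorem 1.1]. If $n\ge3$ and a unitary representation of $\mathrm{GL}_n(\mathbb Q_p)$ has no nonzero $\mathrm{SL}_n(\mathbb Q_p)$-invariant vector, then $|\langle gv,w\rangle|\ll p^{-1/2}\|v\|\|w\|$ for all $\mathrm{GL}_n(\mathbb Z_p)$-invariant $v,w$, uniformly in $p$.

It follows that $\|T_p\varphi\|\ll p^{-1/2}$. Since $\mathcal X$ is finite, the proportion in question tends to the measure of $[I_n]$, uniformly in $L$. ∎

**Proposition 4.2.** *For $L$ in the genus, the number of exceptional $T\in\mathrm{Herm}(L)$ with eigenvalues in $[-H,H]$ is $O(H^{n^2-1/2}\log H)$.*

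*Proof.* Let $p$ be as in Lemma 4.1. Reduction modulo $\pi$ identifies $\mathrm{Herm}(L)/p\,\mathrm{Herm}(L)$ with $\mathrm M_n(\mathbb F_p)$.

A random matrix over $\mathbb F_p$ stabilizes a given hyperplane with probability $p^{1-n}$, and these events are pairwise independent. Let $\xi$ be the number of stable hyperplanes with $L_W\simeq I_n$. Its mean $\mu$ is at least $c$, and its second moment is at most $\mu+\mu^2$. Hence $\xi>0$ with probability at least $c/(1+c)$.

An exceptional $T$ has $\xi=0$. So the exceptional operators avoid a fixed positive proportion of the classes modulo every large $p\equiv1\pmod4$. They lie in a box of side $O(H)$.

By the large sieve [Se, §12.1], a subset of such a box in $\mathbb Z^r$ which avoids a fixed positive proportion of the classes modulo each of $M$ primes $p\le\sqrt H$ has $O(H^r/M)$ elements. Here $r=n^2$ and $M\gg\sqrt H/\log H$. ∎

**Proposition 4.3.** *Let $f$ be irreducible and totally real, and let $D_K$ be the discriminant of $K$. Assume that $f$ is the characteristic polynomial of a Hermitian matrix over $\mathbb Z_2[i]$. Then, for every $\delta>0$, there are $\gg_\delta D_K^{1/2-\delta}$ non-isomorphic pairs $(L,T)$ with $L$ in the genus of $I_n$ and $T\in\mathrm{Herm}(L)$ of characteristic polynomial $f$.*

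*Proof.* Put $E=K(i)$ and $K_v=K\otimes\mathbb Q_v$. We first choose local data $\lambda_v\in K_v^\times$.

- At $2$, the hypothesis gives $\lambda_2$ and an $\alpha$-stable lattice on which $h_{\lambda_2}\simeq I_n$.
- At an odd prime $p$, take $\lambda_p=1$ and the lattice $\mathbb Z_p[i][\alpha]$. It is unimodular, hence isomorphic to $I_n$.
- At infinity, take $\lambda_\infty=f'(\alpha)$, so that the form is positive definite.

The product of the Hilbert symbols $(-1,\lambda_v)$ over the places of $K$ above $v$ is $(-1,N\lambda_v)_{\mathbb Q_v}$. It equals $1$ for odd $p$. By (2.1), it equals $(-1,(-1)^{n(n-1)/2})_{\mathbb Q_v}$ for $v=2,\infty$. The product over all places is therefore $1$.

By class field theory, some $\lambda\in K^\times$ agrees with every $\lambda_v$ modulo local norms from $E$. We transport the local lattices to the form $h_\lambda$, keeping $\mathbb Z_p[i][\alpha]$ at almost all $p$. They define an $\alpha$-stable lattice $L\subset E$ in the genus of $I_n$.

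For any finite idele $y$ of $E$, the lattice $(y/\bar y)L$ has the same properties. The ideal class of its $\mathcal O_E$-span depends only on the isomorphism class of the pair. So the number of pairs is at least the number of ideal classes of the form $\mathfrak B/\bar{\mathfrak B}$, namely
$$h_E\big/\big|\mathrm{Cl}_E^{\mathrm{Gal}(E/K)}\big|.$$

At most $2n$ places of $K$ ramify in $E$. Chevalley's ambiguous class number formula therefore bounds the denominator by $4^nh_K$. For fields $F$ of fixed degree, the Brauer–Siegel theorem [Br] gives $h_FR_F=|D_F|^{1/2+o(1)}$. Since $R_E\le2^{n-1}R_K$ and $|D_E|\ge D_K^2$, we obtain $h_E/h_K\gg_\delta D_K^{1/2-\delta}$. ∎

## 5. Proof of the main results and examples

We recall each statement before proving it, starting with the result on denominators.

**Theorem 5.1.** *For every $\varepsilon>0$ there is $m\ge1$ such that every admissible totally real $f$, outside a set of upper density at most $\varepsilon$, is the characteristic polynomial of a symmetric matrix of $\frac1m\mathrm M_n(\mathbb Z)$.*

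*Proof.* Apply Lemma 2.4 with $\varepsilon/2$, and let $S$ be the set of primes $p\le P$. Then apply Proposition 3.7 to $S$, $N$ and $\varepsilon/2$. Let $f\in\mathcal P(H)$ be admissible and outside both exceptional sets.

**Step 1: a character of $G/G_0$.** For $v\in S\cup\{\infty\}$, choose $\lambda_v\in(K\otimes\mathbb Q_v)^\times$ such that $b_{\lambda_v}\simeq I_n$. This is possible by Lemma 2.2. Define a character of $G$ by
$$\sigma(u)=\prod_{v\in S\cup\{\infty\}}\ \prod_{w\mid v}(u,\lambda_v)_w.$$

Let $a$ be a squarefree integer representing an element of $G_0$. Suppose that a prime $p\notin S$ divides $a$. Then all ramification indices above $p$ are even, so $v_p(D_K)\ge n/2>1$. This contradicts (2.5). Hence $a$ is supported on $S$.

By (2.1), $N\lambda_v\equiv(-1)^{n(n-1)/2}$ modulo squares. Hilbert reciprocity now gives
$$\sigma(a)=\prod_{v\in S\cup\{\infty\}}\big(a,(-1)^{n(n-1)/2}\big)_{\mathbb Q_v}=1.$$
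By Proposition 3.7, we have $\sigma=\psi_{\mathfrak q}$ for a prime $\mathfrak q$ of norm $q^2$, with $q\in\mathcal Q$.

**Step 2: a global transfer.** Let $z$ be the idele of $K$ equal to $\lambda_v$ above each $v\in S\cup\{\infty\}$, to a uniformizer at $\mathfrak q$, and to $1$ elsewhere. For all $u\in G$,
$$\prod_w(u,z_w)_w=\sigma(u)\psi_{\mathfrak q}(u)=1.$$
Thus $z$ has trivial Artin symbol in $K(\sqrt G)$. This field is the maximal abelian extension of exponent two unramified outside $S\cup\{\infty\}$. By class field theory, $z$ is the product of an element $\lambda\in K^\times$, the square of an idele, and an idele which is a unit everywhere and equals $1$ above $S\cup\{\infty\}$.

It follows that $b_\lambda\simeq I_n$ over $\mathbb Q_v$ for $v\in S\cup\{\infty\}$. Also $\lambda\mathcal O_K=\mathfrak q\,\mathfrak s\,\mathfrak a^{-2}$, where $\mathfrak s$ is squarefree and supported above $S$. By (3.1), $L=\nu\mathfrak a$ is an $\alpha$-stable positive definite integral lattice, with
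$$\det L=q^2\nu^{2n-2}N\mathfrak s.$$

**Step 3: this transfer is the unit form.** The determinant is positive. It has even valuation outside $S$, and it is a local square at the primes of $S$. So it is a square.

By (2.5), the prime factors of $\nu$ lie in $S$. Hence $L$ is unimodular at every $p\notin S\cup\{q\}$, and $b_\lambda\simeq I_n$ over $\mathbb Q_p$ for these primes. The Hasse invariants of $b_\lambda$ and $I_n$ thus agree at all places other than $q$. By the product formula they agree at $q$ as well. The Hasse–Minkowski theorem gives $b_\lambda\simeq I_n$ over $\mathbb Q$.

**Step 4: the denominator.** The determinant of $L$ is bounded in terms of $S$, $N$ and $\mathcal Q$. So $L$ belongs to a finite list of isometry classes, which does not depend on $f$ or $H$.

Embed each class of the list that is rationally isometric to $I_n$ in the standard space $\mathbb Q^n$. Choose $m_1$ such that all these lattices lie between $m_1\mathbb Z^n$ and $m_1^{-1}\mathbb Z^n$. Then $\alpha$ acts on $\mathbb Q^n$ by a symmetric matrix with characteristic polynomial $f$. This matrix preserves $L$, so its entries lie in $m_1^{-2}\mathbb Z$. We take $m=m_1^2$. ∎

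**Theorem 5.2.** *The characteristic polynomials of symmetric matrices of $\mathrm M_n(\mathbb Z)$ have positive lower density.*

*Proof.* Let $\beta>0$ be the lower density of admissible polynomials, given by Lemma 2.6. Apply Theorem 5.1 with $\varepsilon=\beta/2$.

If $f$ is the characteristic polynomial of a symmetric $M\in\frac1m\mathrm M_n(\mathbb Z)$, then $m^nf(X/m)$ is that of the integer matrix $mM$. The map $f\mapsto m^nf(X/m)$ injects $\mathcal P(H/m)$ into $\mathcal P(H)$. The lower density is therefore at least $\beta/(2m^d)$. ∎

*Proof of Corollary 1.2.* A symmetric matrix with eigenvalues in $[-H,H]$ has entries in $[-H,H]$. So at least $c_1H^d$ spectra occur, among at most $c_2H^d$ matrices. At least half of these spectra belong to at most $2c_2/c_1$ matrices each. ∎

**Theorem 5.3.** *Outside a set of density zero, a totally real $f$ which is the characteristic polynomial of a Hermitian matrix over $\mathbb Z_2[i]$ is so over $\mathbb Z[i]$. If $n$ is odd, the least size of a symmetric integer matrix with minimal polynomial $f$ is $n$ or $2n$ for almost every $f$.*

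*Proof.* Fix $\varepsilon>0$. Consider the irreducible $f\in\mathcal P(H)$ which satisfy (2.5) and the local condition, but are not realized over $\mathbb Z[i]$. For these, $D_K\gg_\varepsilon H^{n(n-1)}$.

By Proposition 4.3, each of them gives $\gg_\varepsilon H^{n(n-1)/2-1/4}$ exceptional operators on a fixed set of representatives of $\mathcal X$. By Proposition 4.2, there are $O_\varepsilon(H^{d-1/4}\log H)$ such polynomials. Since $\varepsilon$ is arbitrary, the first assertion follows.

If $n$ is odd, the local condition always holds, by Lemma 2.3. If $A+iB$ is Hermitian with characteristic polynomial $f$, then
$$\begin{pmatrix}A&-B\\B&A\end{pmatrix}$$
is symmetric with characteristic polynomial $f^2$. For irreducible $f$, its minimal polynomial is $f$. Finally, any integer matrix with irreducible minimal polynomial $f$ has size divisible by $n$. ∎

Together with Lemma 2.3, this proves Theorem 1.4.

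**Remark 5.4.** The proportion in Theorem 1.1 is small when $n$ is large. By the Weyl integration formula, the mean number of symmetric integer matrices per element of $\mathcal P(H)$ tends to $\prod_{j=1}^n\pi^{j/2}/\Gamma(j/2)$. Conjugating by signed permutation matrices shows that an irreducible polynomial which occurs does so at least $2^{n-1}n!$ times. The upper density is therefore at most
$$\frac1{2^{n-1}n!}\prod_{j=1}^n\frac{\pi^{j/2}}{\Gamma(j/2)}.$$
This is less than $1$ for $n=3$ and for $n\ge11$, and it tends to $0$. So, for $n=3$ and for odd $n\ge11$, each of the two sizes in Theorem 1.4 is optimal for a positive proportion of polynomials.

**Remark 5.5.** The polynomials produced in Theorem 5.2 have the form $m^nf(X/m)$. We do not prove that characteristic polynomials have positive density among polynomials with squarefree discriminant, nor that the density in Theorem 1.1 exists.

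**Example 5.6.** The polynomial $f=X^3-4X-1$ is a known example of a totally real cubic with no symmetric realization in $\mathrm M_3(\mathbb Z)$. Indeed, such a matrix would have trace $0$, and the squares of its entries would sum to $8$. Since $f$ is irreducible, the only possibility is a diagonal $(1,-1,0)$ up to order, with off-diagonal entries $\pm1$. The determinant is then $\pm2$ instead of $1$.

However, $f$ is the characteristic polynomial of both
$$\frac12\begin{pmatrix}3&2&1\\2&-2&2\\1&2&-1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1&1+i&1\\1-i&-1&0\\1&0&0\end{pmatrix}.$$
Its least denominator is therefore $2$, and the smallest symmetric integer matrix with minimal polynomial $f$ has size $6$.
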